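\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ess}{ess}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ol}{\overline}

\begin{document}

\title[Uniform Zilber--Pink for curves]{Uniformity in the Zilber--Pink Conjecture for Curves in Families of Abelian Varieties}
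\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a curve of bounded degree in a fiber of a complex abelian scheme. We prove that, apart from the obvious exceptions, it meets the union of the flat subgroup schemes of codimension at least two, translated by a group of rank $\varrho$, in at most $c^{1+\varrho}$ points. The constant $c$ depends neither on the curve nor on the fiber. For example, if a curve in the $n$-th power of an elliptic curve lies in no proper algebraic subgroup, then the number of its points whose coordinates satisfy two independent linear relations over $\IZ$ is bounded in terms of $n$ and the degree alone. The proof combines equidistribution for real endomorphisms with Dyson's lemma and the product theorem.
\end{abstract}

\maketitle

We fix an irreducible complex variety $S$, an abelian scheme $\cA\to S$, and a symmetric relatively ample line bundle $\mathcal L$ on $\cA$, with respect to which degrees are taken. For $s\in S(\IC)$, we put
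\[
\cA_s^{[2]}=\bigcup_{\substack{\varphi\in\End(\cA/S)\\ \dim\varphi(\cA_s)\ge2}}\ker(\varphi|_{\cA_s}).
\]
If $S$ is normal, then by Poincar\'e reducibility this is the fiber over $s$ of the union of all flat subgroup schemes of codimension at least $2$. If $\End(\cA/S)$ has finite index in $\End(\cA_s)$, for instance if $S$ is a point, it is the union of all algebraic subgroups of $\cA_s$ of codimension at least $2$.

The conjectures of Bombieri, Masser, and Zannier \cite{BMZ}, Zilber \cite{Zi}, and Pink \cite{Pi} predict that a curve $C\subset\cA_s$ lying in no proper algebraic subgroup has finite intersection with $\cA_s^{[2]}$. Habegger and Pila \cite{HP} proved this over $\IQbar$, using a height bound of R\'emond \cite{Re}, and Barroero and Dill \cite{BD} extended it to $\IC$. A count of parameters suggests much more. The curves of bounded degree in the fibers of $\cA$ form a family of finite dimension, and each marked point in $\cA_s^{[2]}$ adds one parameter but imposes two conditions. Stoll \cite[Section 2]{St} used such a count to show that Pink's conjecture for abelian schemes implies the uniform Mordell--Lang conjecture for curves. In the present setting, it leads to the following question.

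\textbf{Uniform Zilber--Pink problem for curves.} \textit{Is $\#(C\cap\cA_s^{[2]})$ bounded as $s$ ranges over $S(\IC)$ and $C$ ranges over the irreducible curves of degree at most $d$ that lie in no proper algebraic subgroup of $\cA_s$?}

We answer this affirmatively, and we allow translation by a group of finite rank.

\begin{theorem}[uniform Zilber--Pink for curves]\label{thm:main}
For each $d\ge1$ there is a constant $c_1=c_1(\cA,\mathcal L,d)$ with the following property. Let $s\in S(\IC)$, let $\Gamma\subset\cA_s(\IC)$ be a subgroup of finite rank $\varrho$, and let $C\subset\cA_s$ be an irreducible curve of degree at most $d$. Suppose that $C\not\subset\gamma+H$ for every $\gamma\in\Gamma$ and every proper algebraic subgroup $H\subset\cA_s$. Then
\[
\#\bigl(C\cap(\Gamma+\cA_s^{[2]})\bigr)\le c_1^{1+\varrho}.
\]
\end{theorem}

The $n$-th fibered power of the Legendre family gives a concrete instance.

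\begin{corollary}
Let $E$ be a complex elliptic curve, and let $C\subset E^n$ be an irreducible curve of degree $d$ for the product polarization that lies in no proper algebraic subgroup. The number of points of $C$ whose coordinates generate a group of rank at most $n-2$ is bounded in terms of $n$ and $d$ only.
\end{corollary}

If $\End(\cA/S)=\IZ$, then $\cA_s^{[2]}$ consists of torsion points and Theorem \ref{thm:main} is the uniform Mordell--Lang theorem for curves. That theorem is due to Dimitrov, Gao, and Habegger \cite{DGH} and K\"uhne \cite{Ku} for curves in their Jacobians, and to Gao, Ge, and K\"uhne \cite{GGK} in general. It also handles any fixed finite set of abelian subschemes, by passing to quotients. It does not handle infinitely many, because the images of $C$ in the quotients have unbounded degree.

For the full intersection, Dogra and Pandit \cite[Theorem 1]{DP} recently gave an explicit cardinality bound. It depends on a prime of good reduction and requires the simple factors to occur with small multiplicity, which excludes $E^n$. A proof of the Zilber--Pink conjecture for subvarieties of any dimension in a fixed abelian variety has been announced in \cite{OAI}, without uniform bounds. Zilber's uniformity argument \cite{Zi} can be applied to such a statement to let the curve vary, but the abelian variety has to stay fixed. Barroero and Capuano \cite{BC} proved finiteness for a curve in an abelian scheme that dominates the base; this concerns a single curve and says nothing about curves in the fibers.

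Two limits of Theorem \ref{thm:main} should be noted. We give no value for $c_1$. Moreover, subgroups that exist only in special fibers, such as the additional subgroups of $E^n$ when $E$ has complex multiplication, are covered only after restricting $S$ to the locus where they exist. We do not prove a bound that is uniform over all these loci.

Theorem \ref{thm:main} is deduced from a statement that also admits perturbations of small height. For a fixed curve in a power of an elliptic curve, sets of this kind were studied by Viada \cite{Vi}. We write $\widehat h$ for the fiberwise N\'eron--Tate height of $\mathcal L$.

\begin{theorem}[uniform Zilber--Pink plus Bogomolov]\label{thm:small}
Suppose that $S$, $\cA$, and $\mathcal L$ are defined over $\IQbar$. For each $d\ge1$ there is a constant $c_2=c_2(\cA,\mathcal L,d)>0$ with the following property. Let $s\in S(\IQbar)$, let $\Gamma\subset\cA_s(\IQbar)$ be a subgroup of finite rank $\varrho$, let $C\subset\cA_s$ be an irreducible curve over $\IQbar$ of degree at most $d$, and let $B$ be the abelian subvariety generated by $C-C$. Then at most $c_2^{1+\varrho}$ points $P\in C(\IQbar)$ satisfy an equation
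\[
\varphi(P-\gamma-x)=0
\]
with $\gamma\in\Gamma$, $x\in B(\IQbar)$, $\widehat h(x)\le c_2^{-1}$, $\varphi\in\End(\cA/S)$, and $\dim\varphi(B)\ge2$.
\end{theorem}

We now outline the proof. A subgroup of codimension at least $2$ gives a projector of rank at least $2$ in the real endomorphism algebra of the Jacobian of $C$. These projectors form a compact set. So if there are many solutions, then many of them are almost annihilated, modulo $\Gamma$, by one real projector $e$. Section \ref{sec:gap} provides a gap principle for $e$. The size of the gap is governed by the smallest quotient $C_0$ of $C$ through which $e$ factors.

The main difficulty is that $C_0$ may have far smaller height than $C$, as happens when the branch points of $C\to C_0$ move. The error made in replacing a subgroup by $e$ is then as large as the main term. We show that this error is carried by a tower of curves $C\to C_q\to\dots\to C_0$ with widely separated heights (Lemma \ref{lem:pattern}). Next we bound the number of points satisfying the resulting approximate relation. If many of them have comparable heights on $C_0$, the gap principle yields an auxiliary polynomial that contradicts Dyson's lemma. If these heights are widely separated, we use that each $C_i$ has boundedly many moduli and obtain a contradiction to the product theorem.

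Several ideas are taken from earlier work. The gap principle rests on the height inequality of \cite{DGH} and on K\"uhne's version in families \cite{Ku} of the equidistribution argument of Ullmo \cite{Ul} and Zhang \cite{Zh98}. We use both in the general form given by Yuan and Zhang \cite{YZ}. Adelic line bundles with real coefficients appear in this context in \cite{DM,Ge}. Section \ref{sec:aux} follows the method of Vojta \cite{Vo} and Faltings \cite{Fa}, and Proposition \ref{prop:vojta} is close to Dill's inequality \cite{Di}. From \cite{OAI} comes the device of applying this method to projections of a single point at different height scales, with the slower coordinates repeated in each faster factor. The same paper uses arithmetic positivity to treat the lowest scale. No result of \cite{OAI} is assumed here.

\textbf{Notation and conventions.} \textit{Ultrapowers.} We fix a non-principal ultrafilter on $\IN$ and write ${}^*X$ for the ultrapower of $X$. An object is \textit{internal} if it is the ultraproduct of a sequence of ordinary objects. Theorems on ordinary objects apply to internal ones term by term. The word \textit{real} always refers to $\IR$. For $a,b\in{}^*\IR$, we write $a=O(b)$ if $|a|\le cb$ for some real $c$, and $a=o(b)$ if this holds for every real $c>0$. We write $a\asymp b$ if $a=O(b)$ and $b=O(a)$, and $a\approx b$ if $a-b$ is infinitesimal. The standard part of a finite element is $\st(a)$.

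We use countable saturation: a countable family of internal sets with the finite intersection property has a common element. It has the following consequences. An infinite internal set is uncountable. A countable cover of an internal set by internal sets has a finite subcover. An internal function that is finite (resp.\ infinitesimal) at each point has finite (resp.\ infinitesimal) supremum.

\textit{Varieties.} The field $\IK={}^*\IQbar$ is algebraically closed. Varieties and morphisms over $\IK$ are meant in the usual sense. They are thus represented by sequences over $\IQbar$ whose equations have bounded degree. Properties such as integrality, smoothness, and finiteness pass to almost all terms (compare \cite{DS}). To use complex analysis, we descend to a countable algebraically closed subfield of $\IK$ and embed it in $\IC$.

\textit{Real homomorphisms.} Abelian varieties carry polarizations, Jacobians the canonical one and products the product polarization. The adjoint of $\varphi\in\Hom(B,B')\otimes\IR$ is $\varphi^\dagger$. A \textit{projector} is an element $e$ of $\End(B)\otimes\IR$ or $\End(B)\otimes{}^*\IR$ with $e=e^2=e^\dagger$. Its \textit{rank} is its complex rank on the Lie algebra, that is, half its trace on homology. Each left ideal of $\End(B)\otimes\IR$ is generated by a unique projector.

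\textit{Places.} Heights and arithmetic intersection numbers are absolute. Sums $\sum_v$ over the places of a number field $F$ include the weights $[F_v:\IQ_v]/[F:\IQ]$.

\section{Heights}

\subsection{Scales}
A \textit{scale} is an element $T=2^k$ with $k\in{}^*\IZ$ and $k\ge0$. Put
\[
\IK(T)=\{a\in\IK\mid h(a)=O(T)\},\qquad \IK^\circ(T)=\{a\in\IK\mid h(a)=o(T)\},
\]
the latter only for infinite $T$. These are algebraically closed subfields of $\IK$ containing $\IQbar$.

Let $B$ be an abelian variety over $\IK$, represented by $(B_i)$. We write $V(B)$ for the ultraproduct of the spaces $B_i(\IQbar)\otimes\IR$. It carries the N\'eron--Tate scalar product, with norm $|\cdot|$. Elements of $\Hom(B,B')\otimes\IR$ act on these spaces with finite operator norm, compatibly with adjoints.

\begin{lemma}\label{lem:ST}
If $B$ and $x\in B(\IK)$ are defined over $\IK(T)$, then $|x|^2=O(T)$. If they are defined over $\IK^\circ(T)$, then $|x|^2=o(T)$.
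\end{lemma}

\begin{proof}
Over a finitely generated $\IQbar$-subalgebra of $\IK(T)$, the variety $B$ extends to a polarized abelian scheme and $x$ to a section. By the Silverman--Tate theorem \cite[Theorem A.1]{DGH}, the N\'eron--Tate height of this section at an algebraic point $t$ is at most a constant times $1+h(t)$. This gives the first claim. The second follows because finitely many elements of $\IK^\circ(T)$ lie in $\IK(T')$ for some $T'=o(T)$.
\end{proof}

\subsection{Curves and their quotients}
Let $C$ be a smooth projective curve of genus $g\ge2$ over $\IK$, with Jacobian $J$. Fix projective embeddings over $\IQbar$ of the coarse moduli spaces $M_g$ and $M_{g,1}$. Let $H(C)$ be the least scale exceeding the height of the moduli point of $C$. For $P\in C(\IK)$, define $\tau(C,P)$ in the same way from the moduli point of $(C,P)$. Thus $C$ has a model over $\IK(T)$ if and only if $H(C)=O(T)$, and $(C,P)$ has one if and only if $\tau(C,P)=O(T)$. Put
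\[
[P]=P-\frac{K_C}{2g-2}\in V(J).
\]
Lemma \ref{lem:ST} shows that $|[P]|^2=O(\tau(C,P))$.

A \textit{quotient} of $C$ is a non-constant map $p:C\to C'$ to a smooth projective curve of genus at least $2$. By the theorem of de Franchis and Severi, there are only finitely many up to isomorphism. They descend to every algebraically closed field of definition of $C$, and models over such a field are unique. Writing $\tau(C',P)$ for $\tau(C',p(P))$, we therefore have
\begin{equation}\label{eq:tau}
\tau(C,P)\asymp H(C)+\tau(C',P).
\end{equation}
To the quotient we attach the projector $e_{C'}=p^*p_*/\deg p$. Note that
\begin{equation}\label{eq:const}
e_{C'}[P]-p^*[p(P)]/\deg p\quad\text{is independent of }P.
\end{equation}

\begin{lemma}\label{lem:Ce}
Let $e\in\End(J)\otimes\IR$ be a projector of rank at least $2$. Among the quotients $C'$ with $e=ee_{C'}$, there is one, denoted $C_e$, that is dominated by all others. Over $\IC$, let $W\subset H^0(C,\Omega^1)$ be the image of $e^*$ and let $0\ne\omega\in W$. The function field of $C_e$ is the smallest extension of $\IC$ in $\IC(C)$ that contains $W/\omega$ and is stable under $f\mapsto df/\omega$.
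\end{lemma}

\begin{proof}
We have $e=ee_{C'}$ if and only if $W\subset p^*H^0(C',\Omega^1)$. In that case $\IC(C')$ contains the field just described. Conversely, this field contains a non-constant function $f$ because $\dim W\ge2$, and $\omega=df/(df/\omega)$. So all elements of $W$ are pulled back from differentials on the corresponding curve. These differentials are regular since their pullbacks are. In particular, the curve has genus at least $2$.
\end{proof}

We call $e$ \textit{primitive} if it has rank at least $2$ and $C_e=C$. For $p:C\to C_e$, the element $p_*ep^*/\deg p$ is a primitive projector on the Jacobian of $C_e$.

\subsection{Adelic line bundles}
Let $Z$ be an integral projective variety of dimension $n$ over $\IQbar$. We use adelic $\IQ$-line bundles $\ol D$ on $Z$ as in \cite{Zh95,YZ}, with underlying bundle $D$, height $h_{\ol D}$, and essential minimum $\ess(\ol D)$. For a number $\theta$, we obtain $\ol D+\theta$ by multiplying the archimedean metrics by $\exp(-\theta)$. This raises heights by $\theta$. A \textit{small section} of $\ol D$ is a non-zero section of a positive multiple $kD$ whose norm is at most $1$ everywhere at every place.

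Intersection numbers of nef adelic bundles on effective cycles are non-negative. If $\ol D$ is nef and $D$ is ample, Zhang's theorem \cite[Theorem 1.10]{Zh95} gives
\begin{equation}\label{eq:zhang}
D^n\ess(\ol D)\le\ol D^{n+1}\le(n+1)D^n\ess(\ol D).
\end{equation}
If $\ol D_1$ and $\ol D_2$ are nef, Yuan's theorem (\cite{Yu}, \cite[Theorem 5.2.2]{YZ}) shows that $\ol D_1-\ol D_2$ has a small section whenever
\begin{equation}\label{eq:yuan}
\ol D_1^{n+1}>(n+1)\,\ol D_1^n\cdot\ol D_2.
\end{equation}

\subsection{Two zero estimates}
Let $G\ne0$ be a multihomogeneous polynomial over $\IQbar$ on $\IP^{n_1}\times\dots\times\IP^{n_m}$, of degrees $\delta_1\ge\dots\ge\delta_m>0$. Its \textit{index} at a point is the least value of $\sum_j|\alpha_j|/\delta_j$ over the multi-indices $(\alpha_1,\dots,\alpha_m)$ of its non-zero Taylor coefficients there.

\textit{Dyson's lemma} (Esnault and Viehweg \cite[Theorem 0.4]{EV}). Let all $n_j$ equal $1$ and let $0<\sigma\le1$. Suppose that $G$ has index at least $\sigma$ at $t\ge2$ points whose $j$-th coordinates are pairwise distinct for each $j$. Then
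\begin{equation}\label{eq:dyson}
\frac{t\sigma^m}{m!}\le\prod_{j=1}^m\Bigl(1+(t-2)\sum_{i>j}\frac{\delta_i}{\delta_j}\Bigr).
\end{equation}

\textit{The product theorem} (Faltings \cite{Fa}, in the form of Evertse \cite[Corollary]{Ev}). For $m\ge2$ and $0<\sigma\le1$, there is a constant $c=c(\sigma,n_1,\dots,n_m)$ with the following property. Suppose that $\delta_j/\delta_{j+1}\ge c$ for all $j<m$ and that $G$ has index at least $\sigma$ at $(y_1,\dots,y_m)$. Then some $y_j$ lies on a proper subvariety of $\IP^{n_j}$ of degree at most $c$ and height at most $c(\delta_1+h(G))/\delta_j$.

\section{The gap principle for real projectors}\label{sec:gap}

The purpose of this section is to prove the following statement.

\begin{proposition}\label{prop:gap}
Let $C$ be a smooth projective curve of genus $g\ge2$ over $\IK$, let $e\in\End(J)\otimes\IR$ be a primitive projector, and let $P\in C(\IK)$. Only countably many $Q\in C(\IK)$ satisfy $|e(Q-P)|^2=o(\tau(C,P))$.
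\end{proposition}

Let $k\subset\IK$ be the algebraic closure of the field generated over $\IQbar$ by the moduli point of $(C,P)$. It is countable. Spreading out over a finitely generated subfield of $k$, we get a smooth affine variety $S$ over $\IQbar$ and a smooth family of curves $\cC\to S$ with a section $P$. We may assume that all endomorphisms of $J$ extend to the relative Jacobian and that $S\to M_{g,1}$ is quasi-finite. \textit{In this section, $S$ denotes this variety.} The points of $S(\IC)$ that are generic over $\IQbar$ are dense, and $e$ is primitive on the fibers over them. We write $\cC^{[m]}$ for the $m$-th fibered power of $\cC$.

The height $|e(Q-P)|^2$ on $\cC$ comes from a real linear combination of canonically metrized symmetric line bundles on the relative Jacobian. We describe its curvature form $\beta$. Let $r\ge2$ be the rank of $e$. Over a small ball in $S(\IC)$, choose a locally constant symplectic basis of $eH_1(\cC_s,\IR)$. Its first half is a holomorphic frame of $e\Lie(J_s)$, in which the whole basis has matrix $(1,\Pi(s))$ with $Y=\operatorname{Im}\Pi>0$. On the universal cover of the family, $z=e\int_P^Q$ is a holomorphic map to $\IC^r$. Put $b=Y^{-1}\operatorname{Im}z$. Up to a positive constant,
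\begin{equation}\label{eq:betti}
\beta=i\,(dz-d\Pi\,b)^t\wedge Y^{-1}\,\ol{(dz-d\Pi\,b)}.
\end{equation}
Indeed, both sides are pulled back from forms on the relative Jacobian that are constant in Betti coordinates and agree on the fibers (see \cite[Section 2]{DGH} for the computation). We call $Q\in\cC_s(\IC)$ \textit{ordinary} if $dz$ does not vanish on the tangent line of $\cC_s$ at $Q$. All but finitely many points of each fiber are ordinary.

\begin{lemma}\label{lem:nondeg}
For some $m\ge1$, the form $\sum_{a=1}^m\mathrm{pr}_a^*\beta$ is positive definite at some point of $\cC^{[m]}(\IC)$.
\end{lemma}

\begin{proof}
For an ordinary point $Q\in\cC_s$, let $E_Q$ be the image of $\ker\beta_Q$ in the tangent space of $S$ at $s$. Suppose that $\bigcap_QE_Q=0$ for some $s$. Then finitely many points $Q_1,\dots,Q_m$ already give the zero intersection. A null vector of $\sum\mathrm{pr}_a^*\beta$ at $(Q_1,\dots,Q_m)$ is then vertical, hence zero, and we are done.

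Assume therefore that for every $s$ there is a vector $\xi\ne0$ in all the $E_Q$. In local coordinates $(s,w)$ on $\cC$, equation \eqref{eq:betti} gives
\[
\bigl(\partial_\xi z-(\partial_\xi\Pi)b\bigr)\wedge\partial_wz=0\quad\text{in }\textstyle\bigwedge^2\IC^r
\]
for all $w$. Differentiating with respect to $\ol w$, we obtain
\[
\bigl((\partial_\xi\Pi)Y^{-1}\,\ol{\partial_wz(w')}\bigr)\wedge\partial_wz(w)=0
\]
for $w'=w$. The left side is holomorphic in $w$ and antiholomorphic in $w'$, so it vanishes identically. The vectors $\partial_wz(w)$ span $\IC^r$, and $r\ge2$. We conclude that
\begin{equation}\label{eq:xi}
\partial_\xi\Pi=0,\qquad\partial_\xi z\wedge\partial_wz=0.
\end{equation}
After expansion in $w$, these are linear equations for $\xi$ with coefficients holomorphic in $s$. On a small ball where their rank is maximal, they are solved by a holomorphic vector field without zeros. Let $\Delta$ be a small integral disc of this field through a point $s_0$ that is generic over $\IQbar$.

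On $\Delta$ the matrix $\Pi$ is constant. Hence $dz_1,\dots,dz_r$ are closed holomorphic forms on the surface $\cC|_\Delta$, and they are pairwise proportional by \eqref{eq:xi}. Consider the meromorphic functions on this surface obtained from the ratios $dz_j/dz_1$ by repeated application of $f\mapsto df/dz_1$. Each of them satisfies $df\wedge dz_1=0$. By Lemma \ref{lem:Ce}, finitely many of them, say $f_1,\dots,f_l$, restrict to generators of $\IC(\cC_{s_0})$. Near a general point of $\cC_{s_0}$ they are functions of $z_1$ alone. For $s$ near $s_0$, their restrictions to $\cC_s$ therefore satisfy the same algebraic relations, and they define a dominant map $\cC_s\to\cC_{s_0}$. This map is an isomorphism because both curves have genus $g\ge2$.

After shrinking $\Delta$, we thus have $\cC|_\Delta=\cC_{s_0}\times\Delta$ and $z(s,Q)=\zeta(Q)-\zeta(P(s))$, where $\zeta=z(s_0,\cdot)$. Since $r\ge2$, the second equation in \eqref{eq:xi} forces $\zeta(P(s))$, and hence $P(s)$, to be constant. This contradicts the quasi-finiteness of $S\to M_{g,1}$.
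\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Take $m$ from Lemma \ref{lem:nondeg}, and put $X=\cC^{[m+2]}$ and $n=\dim X$. At a point $(Q_1,\dots,Q_m,Q',Q'')$ of $X$, set
\begin{align*}
h_1&=\sum_a|e(Q_a-P)|^2+|e(Q'-P)|^2+|e(Q''-P)|^2,\\
h_2&=\sum_a|e(Q_a-P)|^2+|e(Q'-Q'')|^2.
\end{align*}
The corresponding curvature forms $\beta_1,\beta_2$ are smooth and semipositive on $X(\IC)$. Fix $(Q_1,\dots,Q_m)$ as in the lemma. If $Q'=Q''$ is ordinary, then $\beta_1$ is positive definite, whereas $\beta_2$ has a null vector $(0,\dots,0,v,v)$. If $Q'$ and $Q''$ are general, the images of their tangent lines in $\IC^r$ are distinct, so $\beta_2$ is positive definite. Thus $\beta_1^n$ and $\beta_2^n$ are both non-zero, and they are not constant multiples of each other.

Next we realize $h_1$ and $h_2$ by adelic line bundles, working over a number field of definition. As $S$ is affine, each positive definite symmetric $\phi\in\End(J)\otimes\IQ$ gives a strongly nef adelic $\IQ$-line bundle on the relative Jacobian, with height $\langle\phi x,x\rangle$ \cite[Theorem 6.1.1]{YZ}. This bundle depends linearly on $\phi$. Choose a dense open $X^\circ\subset X$ on which the underlying bundles of all the pullbacks in question are trivial. On $X^\circ$ these pullbacks are adelic divisors supported on the boundary. They therefore converge in the boundary topology as $\phi\to e$. The limits are strongly nef adelic line bundles $\ol L_1,\ol L_2$ on $X^\circ$, with heights $h_1,h_2$ and curvature forms $\beta_1,\beta_2$. Their geometric degrees are at least $\int\beta_i^n>0$ \cite[Lemma 5.4.4]{YZ}.

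Suppose that the proposition is false, and put $T=\tau(C,P)$. Among uncountably many points $Q$, we can find $m+2$ that are algebraically independent over $k$. They form a point $x\in X(\IK)$ that is generic over $\IQbar$ and satisfies $h_1(x),h_2(x)=o(T)$.

The height inequality \cite[Theorem 5.3.7]{YZ} applies to nef adelic bundles of positive geometric degree. It gives a real $\varepsilon>0$ such that $h_1\ge\varepsilon h-1$ on a dense open subset of $X$, where $h$ is the height of the image in $M_{g,1}$. Hence $T$ is finite, and $h_1(x)\approx h_2(x)\approx0$.

From the representatives of $x$ we can now extract a generic sequence in $X^\circ(\IQbar)$ along which $h_1$ and $h_2$ tend to $0$. By the fundamental inequality and the equidistribution theorem \cite[Theorems 5.3.3 and 5.4.3]{YZ}, its Galois orbits converge on $X^\circ(\IC)$ both to $\beta_1^n/\deg L_1$ and to $\beta_2^n/\deg L_2$. These two forms then agree on $X(\IC)$ by continuity, which is a contradiction.
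\end{proof}

\section{Auxiliary polynomials}\label{sec:aux}

\textit{Throughout this section we fix the following data.}
\begin{enumerate}
\item[(i)] Scales $T_1,\dots,T_m$ with $T_j=o(T_{j+1})$, and an abelian variety $A$ over $\IK(T_1)$.
\item[(ii)] For each $j$, an integral projective variety $Z_j$ of dimension $n_j\ge1$, a finite surjective morphism $\pi_j:Z_j\to\IP^{n_j}$, and a morphism $f_j:Z_j\to A^{l_j}$, all defined over $\IK(T_j)$.
\item[(iii)] Elements $\psi_j\in\Hom(A^{l_j},A^l)\otimes\IR$ with a common target.
\end{enumerate}
Let $Z$, $\pi$, and $f:Z\to B=\prod A^{l_j}$ be the products of the $Z_j$, $\pi_j$, and $f_j$. Put
\[
n=\sum_jn_j,\qquad\Theta=\prod_jT_j^{n_j},\qquad\Psi=\bigl(\psi_j/\sqrt{T_j}\bigr)_j\in\Hom(B,A^l)\otimes{}^*\IR.
\]
A point $x=(x_j)\in Z(\IK)$ is \textit{moderate} if each $x_j$ is defined over $\IK(T_j)$.

Choose a symmetric $\Phi\in\End(B)\otimes{}^*\IQ$ such that $\Phi-\Psi^\dagger\Psi$ is positive definite and of size $o(1/T_m)$. Let $\ol M$ be the pullback along $f$ of the canonically metrized internal $\IQ$-line bundle with height $\langle\Phi y,y\rangle$. It is nef. By Lemma \ref{lem:ST},
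\begin{equation}\label{eq:hM}
h_{\ol M}(x)\ge|\Psi f(x)|^2\ \text{ for all }x,\qquad h_{\ol M}(x)\approx|\Psi f(x)|^2\ \text{ for moderate }x.
\end{equation}
Let $\ol O_j$ be the pullback to $Z$ along $\pi_j$ of $\mathcal O(1)$, with the metrics that define the Weil height. Put $\ol N_j=\ol O_j/T_j$ and $\ol N=\sum\ol N_j$.

Over $\IC$, let $\mu$ be the pullback of the Riemann form of $A^l$ along the linear map $(v_j)\mapsto\sum\psi_j\,df_j(v_j)$ on the tangent spaces of $Z$. Let $\nu_j$ be the pullback of the Fubini--Study form along $\pi_j$. Rescaling the tangent space of $Z_j$ by $T_j^{-1/2}$ multiplies a form of top degree by $T_j^{-n_j}$. Hence
\begin{equation}\label{eq:geom}
\Theta\cdot M^{n-i}N_{j_1}\cdots N_{j_i}\approx\int_{Z(\IC)}\mu^{n-i}\nu_{j_1}\cdots\nu_{j_i},
\end{equation}
where the error comes from $\Phi-\Psi^\dagger\Psi$. In particular, all geometric intersection numbers of $M$ and the $N_j$ are $O(1/\Theta)$.

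In the next two lemmas, $\ol D=\ol M+\sum b_j\ol N_j+\theta$ with finite $b_j\in{}^*\IQ$ and finite $\theta\in{}^*\IR$. Polydiscs around $\pi(x)$ are taken in standard affine charts.

\begin{lemma}\label{lem:discs}
Let $x$ be a moderate point at which $\pi$ is \'etale. There is a real $c$ such that, for each real $\varepsilon\in(0,1/2)$, there are internal families of radii $r_{j,v}\in(0,1]$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\sum_v\log r_{j,v}^{-1}=O(T_j)$.
\item[(b)] The local inverse of $\pi$ at $x$ is analytic on the open $v$-adic polydisc of radii $(r_{j,v})_j$ around $\pi(x)$.
\item[(c)] On each smaller closed polydisc, the pullback of any integral multiple $k\ol D$ has a frame whose logarithmic norm is constant if $v$ is finite, and varies by at most $ck\varepsilon$ if $v$ is archimedean.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a form of Eisenstein's theorem. Let $u$ be a regular function near a smooth point of a variety, and expand it in \'etale coordinates $y$ centered at that point. Suppose that all these data are defined over $\IK(T)$. Then $u-u(0)$ is a component of the solution $w(y)$, with $w(0)=0$, of a polynomial system $w=Q(y,w)$ over $\IK(T)$ that has no constant terms and no terms linear in $w$ alone. Put $a_v=c_v\max(1,|Q|_v)$, where $c_v=1$ at finite places and $c_v$ is a large real constant otherwise. If $|y|_v<a_v^{-2}$ and $|w|_v\le a_v^{-1}$, then $|Q(y,w)|_v\le a_v^{-1}$. By iteration, $u$ converges and $|u-u(0)|_v\le1$ for $|y|_v<a_v^{-2}$. Moreover $\sum_v\log a_v=O(T)$.

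Choose \'etale coordinates $t$ at $0\in A$ over $\IK(T_1)$. Apply the preceding remark to affine coordinates of $A$ and to $t\circ[2]=2t+\cdots$. It gives radii $\rho_v\le1$ with $\sum_v\log\rho_v^{-1}=O(T_1)$. At a finite place, each closed $t$-polydisc of radius less than $\rho_v^2$ is stable under $[2]$. Now apply the remark at $x_j$, to affine coordinates of $Z_j$ and to the $t$-coordinates of $f_j-f_j(x_j)$. It gives radii $\rho_{j,v}\le1$ with $\sum_v\log\rho_{j,v}^{-1}=O(T_j)$. Set $r_{j,v}=\rho_{j,v}\rho_v^2$ at finite places and $r_{j,v}=\varepsilon\rho_{j,v}$ at archimedean ones. Then (a) and (b) hold.

The function $\log\max(1,|y|_v)$ is constant on polydiscs of radius at most $1$ if $v$ is finite, and is $1$-Lipschitz otherwise. So it remains to prove (c) for $\ol M$.

Let $v$ be finite. By the Schwarz lemma, $f\pi^{-1}-f(x)$ maps the given closed polydisc into a closed $t$-polydisc $U$ of $B$ that is stable under $[2]$. The translate by $f(x)$ of a canonically metrized symmetric bundle is, up to a constant, the product of a symmetric and an antisymmetric bundle with their canonical metrics. Each of these has a frame on $U$. Let $\lambda$ be its logarithmic norm, normalized by $\lambda(0)=0$. Units on $U$ have constant absolute value, so $\lambda\circ[2]$ equals $4\lambda$ or $2\lambda$. As $\lambda$ is bounded, it vanishes.

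Let $v$ be archimedean. On the polydisc of radius $\rho_{j,v}$, lift $f_j\pi_j^{-1}-f_j(x_j)$ to a map $u_j$ into $\Lie(A^{l_j})$ that vanishes at the center. For a line through the center, $\pi_j^{-1}$ embeds the corresponding disc into the preimage of that line. This preimage is an algebraic curve of bounded degree with respect to the pullback of the polarization. So the Dirichlet integral of $u_j$ on the disc, measured with the Riemann form, is at most a real constant independent of $v$. Expanding in a power series, we get $|u_j|\le c'\varepsilon$ on the polydisc of radius $\varepsilon\rho_{j,v}$, with $c'$ real. On $\Lie(B)$, the translated bundle has a frame whose logarithmic norm is a fixed multiple of $\langle\Phi u,u\rangle$. Since $\Phi$ is finite, (c) follows.
\end{proof}

\begin{lemma}\label{lem:poly}
Suppose that $\ol D$ has an internal small section. Then there are $k\in{}^*\IN$ and an internal multihomogeneous polynomial $G\ne0$ on $\prod\IP^{n_j}$, of degrees $\delta_j\asymp k/T_j$, with the following properties.
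\begin{enumerate}
\item[(a)] We have $h(G)\le k\Theta\cdot\ol D\,\ol N_1^{n_1}\cdots\ol N_m^{n_m}+O(k/T_1)$.
\item[(b)] If $x$ is a moderate point at which $\pi$ is \'etale and $\st(h_{\ol D}(x))<0$, then the index of $G$ at $\pi(x)$ is not infinitesimal.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be a section of $kD$ that is small. Taking a power, we may assume that $T_m$ divides $k$. Let $G$ be the norm of $s$ along the finite map $\pi$. Then $\operatorname{div}G=\pi_*\operatorname{div}s$, and $s$ divides $\pi^*G$ locally. By \eqref{eq:geom}, the $j$-th degree of $G$ is $O(k/T_j)$. Multiplication by a monomial arranges that $\delta_j\asymp k/T_j$. It preserves the height and does not lower any order of vanishing.

The sum over all places of the logarithmic Mahler measures of $G$ equals $\ol O_1^{n_1}\cdots\ol O_m^{n_m}\cdot\operatorname{div}s$, by the projection formula. As $s$ is small, this is at most $k\ol D\,\ol O_1^{n_1}\cdots\ol O_m^{n_m}$. It differs from $h(G)$ by $O(\sum\delta_j)$, which proves (a).

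For (b), expand $s$ at $x$ in the coordinates given by $\pi$. Among the multi-indices of non-zero coefficients, choose $\alpha$ so that $w=\sum|\alpha_j|T_j/k$ is minimal. By minimality, the coefficient does not depend on the frame, and it is a non-zero element $s_\alpha$ of the fiber of $kD$ at $x$. The product formula, Cauchy's inequality, and Lemma \ref{lem:discs} give
\[
-kh_{\ol D}(x)=\sum_v\log\|s_\alpha\|_v\le\sum_j|\alpha_j|\sum_v\log r_{j,v}^{-1}+ck\varepsilon\le k\bigl(O(w)+c\varepsilon\bigr).
\]
Choose $\varepsilon$ with $c\varepsilon<-\st(h_{\ol D}(x))$. Then $w$ is not infinitesimal. Since $s$ divides $\pi^*G$, neither is the index of $G$.
\end{proof}

We draw two consequences, one from each zero estimate.

\begin{proposition}\label{prop:dyson}
Suppose that all $Z_j$ are curves. Let $\ol D=\ol M+\sum_{j\ge2}\ol N_j$, and suppose that $\Theta\ol D^{n+1}$ is not infinitesimal. Consider a set of moderate points $x$ with $h_{\ol D}(x)\approx0$, on which each map $x\mapsto\pi_j(x_j)$ is injective. Then this set is countable.
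\end{proposition}

\begin{proof}
Since $D^n=O(1/\Theta)$, there is a real $\theta>0$ with $\ol D^{n+1}>(n+1)\theta D^n$. By \eqref{eq:yuan}, $\ol D-\theta$ has a small section. Let $G$ be the polynomial from Lemma \ref{lem:poly}. The map $\pi$ is \'etale at all but finitely many of the points. If the set were uncountable, there would be a real $\sigma\in(0,1]$ such that $G$ has index at least $\sigma$ at infinitely many of their images. Apply \eqref{eq:dyson} to $t$ of them, where $t>2\,m!/\sigma^m$ is an ordinary integer. The left side exceeds $2$. The right side is $\approx1$ because $\delta_{j+1}=o(\delta_j)$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:vojta}
Suppose that $m\ge2$, that $T_1$ is infinite, that $A$ is defined over $\IK^\circ(T_1)$, and that $Z_j,\pi_j,f_j$ are defined over $\IK^\circ(T_j)$. Suppose also that, for some index $a$, the factor $Z_a$ is a curve and all null vectors of $\mu$ at a general point have zero $a$-th component. Let $x$ be a moderate point such that each $x_j$ is a generic point of $Z_j$ over $\IK^\circ(T_j)$. Then $|\Psi f(x)|$ is not infinitesimal.
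\end{proposition}

\begin{proof}
We first bound the arithmetic intersection numbers. If the coordinates of $\pi(z)$ are internal roots of unity, then $z_j$ is defined over $\IK^\circ(T_j)$. So $h_{\ol M+\ol N}(z)\approx0$ by Lemma \ref{lem:ST}. Such points are Zariski dense in almost every term, so $\ess(\ol M+\ol N)\approx0$. By \eqref{eq:zhang} and nefness, all arithmetic intersection numbers of $\ol M$ and the $\ol N_j$ are $o(1/\Theta)$.

Let $b$ be the generic rank of $\mu$, and put $\nu=\sum\nu_j$. The hypothesis says that $\mu+\nu_a$ also has generic rank $b$, whence $\mu^b\nu_a=0$. On the other hand $\int\mu^b\nu^{n-b}>0$. So there are real constants $c,c'>0$ such that, for all $\eta\in(0,1]$,
\[
\int(\mu+\eta\nu)^n\ge c\,\eta^{n-b},\qquad\int(\mu+\eta\nu)^{n-1}\nu_a\le c'\eta^{n-b}.
\]
Fix a rational $\varepsilon$ with $0<\varepsilon<c/(nc')$. It does not depend on $\eta$.

Assume that $|\Psi f(x)|\approx0$. The height $h_{\ol N}(x)$ is finite. The height $h_{\ol N_a}(x)$ is not infinitesimal, since $\pi_a(x_a)$ is not defined over $\IK^\circ(T_a)$. We can thus fix a rational $\eta\in(0,1]$ such that $\eta h_{\ol N}(x)-\varepsilon h_{\ol N_a}(x)$ has negative standard part. Put $\ol D_1=\ol M+\eta\ol N+\theta$ with $\theta>0$, and $\ol D_2=\varepsilon\ol N_a$. Then
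\begin{multline*}
\Theta\bigl(\ol D_1^{n+1}-(n+1)\ol D_1^n\ol D_2\bigr)\\
=(n+1)\theta\cdot\Theta\bigl((M+\eta N)^n-n\varepsilon(M+\eta N)^{n-1}N_a\bigr)+o(1),
\end{multline*}
where the last term does not depend on $\theta$. By \eqref{eq:geom}, the coefficient of $\theta$ has positive standard part. Hence \eqref{eq:yuan} holds for some infinitesimal $\theta>0$.

Apply Lemma \ref{lem:poly} to $\ol D=\ol D_1-\ol D_2$. The map $\pi$ is \'etale at $x$ by genericity, and $\st(h_{\ol D}(x))<0$. We obtain a polynomial $G$ with $h(G)=o(k)$ and $\delta_1=o(k)$ whose index at $\pi(x)$ is not infinitesimal. By the product theorem, some $\pi_j(x_j)$ lies on a proper subvariety of $\IP^{n_j}$ of finite degree and of height $o(T_j)$. Its Chow form is defined over $\IK^\circ(T_j)$. This contradicts the genericity of $x_j$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:small}}

Both theorems follow from a statement about a single curve over $\IK$.

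\begin{proposition}\label{prop:core}
Let $C$ be a smooth projective curve of genus at least $2$ over $\IK$, with Jacobian $J$, and put $R=\End(J)\otimes\IR$. Let $U\subset V(J)$ be an $R$-stable internal subspace of dimension $u\in{}^*\IN$. Write $P^\perp$ for the component of $[P]$ orthogonal to $U$. Let $\Sigma\subset C(\IK)$ be an internal set. Suppose that for each $P\in\Sigma$ there is a projector $e_P\in R\otimes{}^*\IR$ of rank at least $2$ with $|e_PP^\perp|\approx0$. Then $\#\Sigma\le c^{1+u}$ for some real $c$.
\end{proposition}

We carry out the two deductions first.

\begin{proof}[Proof of Theorem \ref{thm:main} using Theorem \ref{thm:small}]
Spreading out $\cA$, $\mathcal L$, and generators of $\End(\cA/S)$, we may assume that they are defined over an irreducible $\IQbar$-variety, of which $s$ is a complex point. Let $B$ be generated by $C-C$. Suppose that $P\in C$ satisfies $\varphi(P-\gamma)=0$ with $\gamma\in\Gamma$ and $\dim\varphi(\cA_s)\ge2$. Then $C\subset\gamma+\varphi^{-1}(\varphi(B))$. The hypothesis on $C$ gives $\varphi(B)=\varphi(\cA_s)$, so $\dim\varphi(B)\ge2$.

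Take finitely many such points. Together with $s$, $C$, $B$, and the elements $\gamma$ involved, they are defined over a finitely generated $\IQbar$-subalgebra of $\IC$. Specialize at a general closed point of its spectrum. The curve stays irreducible of the same degree, the points stay distinct, and the dimensions $\dim\varphi(B)$ are preserved. The specialized elements $\gamma$ generate a group of rank at most $\varrho$. By Theorem \ref{thm:small} with $x=0$, there are at most $c_2^{1+\varrho}$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small} using Proposition \ref{prop:core}]
Suppose that for each integer $i\ge1$ there is a counterexample with $c_2=i$. Curves of degree at most $d$ in the fibers of $\cA$ form finitely many algebraic families. The counterexamples therefore define an abelian variety $A=\cA_s$ over $\IK$, a curve in $A$ with normalization $C$, and an internal group $\Gamma$ of rank $\varrho\in{}^*\IN$. They also define an internal set $\Sigma\subset C(\IK)$ of solutions, with $\#\Sigma>c^{1+\varrho}$ for every real $c$.

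The induced homomorphism $\alpha:J\to A$ has image $B$, so $C$ has genus at least $2$. Choose $\alpha'\in\Hom(A,J)\otimes\IQ$ such that $\alpha\alpha'$ is the identity on $B$. The image of $P\in C(\IK)$ in $V(A)$ is $\alpha[P]+a$ for a fixed vector $a$. Let $U$ be the internal span of the images of $a$ and $\Gamma$ under $\Hom(A,J)$. It is $R$-stable and has dimension $O(1+\varrho)$.

For $P\in\Sigma$ we have $\varphi\alpha([P]-\alpha'x)=\varphi(\gamma-a)$, with $\varphi\in\End(\cA/S)\otimes{}^*\IZ$ and $|x|\approx0$. Put $\psi=(\varphi\alpha)^\dagger\varphi\alpha$. Then $\psi([P]-\alpha'x)\in U$. The projector $e_P$ onto the image of $\psi$ has rank at least $2$, and it is a polynomial in $\psi$ without constant term. Hence $e_P([P]-\alpha'x)\in U$, and $|e_PP^\perp|\le|\alpha'x|\approx0$. Proposition \ref{prop:core} now contradicts the size of $\Sigma$.
\end{proof}

To prove Proposition \ref{prop:core}, we need a name for the approximate relations that its points satisfy. A \textit{pattern} $\fp$ on $C$ consists of the following data.
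\begin{enumerate}
\item[(i)] A tower of quotients $C\to C_q\to\dots\to C_0$ with $q\ge0$, such that the scales $H_i=H(C_i)$ satisfy $H_i=o(H_{i+1})$ for $1\le i<q$. We write $J_i$ for the Jacobian of $C_i$, $g_i$ for its genus, and $P_i$ for the image in $C_i$ of a point $P\in C(\IK)$.
\item[(ii)] A primitive projector $e\in\End(J_0)\otimes\IR$, and elements $\psi_i\in\Hom(J_i,J_0)\otimes\IR$ for $1\le i\le q$.
\end{enumerate}
With a pattern we associate the internal functions
\[
F_\fp(P)=\frac{e[P_0]}{\sqrt{\tau(C_0,P)}}+\sum_{i=1}^q\frac{\psi_i[P_i]}{\sqrt{H_i}}\in V(J_0),\qquad\kappa_\fp(P)=\frac{\tau(C_0,P)}{H_1},
\]
where $\kappa_\fp=0$ if $q=0$.

\begin{proposition}\label{prop:pattern}
For each pattern $\fp$ there is a real $\varepsilon\in(0,1)$ with the following property. A set of points on which $\kappa_\fp\le\varepsilon$, and whose image under $F_\fp$ has diameter at most $\varepsilon$, has at most $1/\varepsilon$ elements.
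\end{proposition}

In Proposition \ref{prop:core}, we may enlarge $U$ by the $R$-span of the finitely many vectors \eqref{eq:const}. This preserves the hypothesis and increases $u$ by a finite amount. We assume from now on that this has been done. For a pattern, $U_0$ denotes the image of $U$ under the pushforward $V(J)\to V(J_0)$.

\begin{lemma}\label{lem:pattern}
For each $P\in\Sigma$ there is a pattern $\fp$ such that $\kappa_\fp(P)\approx0$ and $F_\fp(P)$ has infinitesimal distance from $U_0$.
\end{lemma}

\begin{proof}
Fix a Euclidean norm on $R$, and consider the quadratic form $\fq(\phi)=|\phi P^\perp|^2$ on $R\otimes{}^*\IR$. By \eqref{eq:const}, every quotient $C'$ satisfies
\begin{equation}\label{eq:qC}
\fq(e_{C'})=O(\tau(C',P)).
\end{equation}
For a scale $T$, let $I(T)$ be the set of standard parts of the finite $\phi$ with $\fq(\phi)=O(T)$. Define $I^\circ(T)$ in the same way with $o(T)$. These are left ideals of $R$, and they form a chain. Take an orthonormal eigenbasis of $\fq$. Then $I(T)$, resp.\ $I^\circ(T)$, is spanned by the standard parts of the basis vectors whose eigenvalues are $O(T)$, resp.\ $o(T)$.

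Each of these ideals $I$ contains $\st(e_P)$, so its generating projector has rank at least $2$. Let $C(I)$ be the quotient attached to this projector by Lemma \ref{lem:Ce}, and put $\tau(I)=\tau(C(I),P)$. If $I\subset I'$, then $C(I')$ dominates $C(I)$, and so $\tau(I)=O(\tau(I'))$ by \eqref{eq:tau}.

Call a scale $T$ \textit{critical} if $T=O(\tau(I^\circ(T)))$. The scale $1$ is critical. Choose a critical $T$ for which $I^\circ(T)$ is maximal. Let $e$ be the projector generating $I^\circ(T)$, and put $C_0=C_e$ and $T_0=\tau(C_0,P)$. Since $T=O(T_0)$, we have $Re\subset I^\circ(T_0)$. So $T_0$ is critical, and maximality gives $I^\circ(T_0)=Re$.

We claim that $\tau(I(T))=O(T)$ for every scale $T\ge T_0$. Otherwise $T'=\tau(I(T))$ satisfies $T=o(T')$. Then $Re\subset I(T)\subset I^\circ(T')$, so $T'$ is critical. By maximality, all three ideals coincide. This gives $T'=T_0$, which is absurd. The claim and \eqref{eq:qC} show that $I(T)$ is generated by $e_{C(I(T))}$ for all $T\ge T_0$.

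Let $T_1<\dots<T_q$ be scales representing the distinct classes, modulo $\asymp$, of the eigenvalues of $\fq$ that are not $O(T_0)$. For $0\le i\le q$, let $e_i$ be the projector generating $I(T_i)$. For $i\ge1$, put $C_i=C(I(T_i))$, so that $e_i=e_{C_i}$. We have
\[
ee_0=e,\qquad e_q=1,\qquad\fq(e_i)=O(T_i),\qquad I^\circ(T_i)=Re_{i-1}\ \ (i\ge1).
\]
For $i\ge1$ we have $e_i\notin I^\circ(T_i)$, so \eqref{eq:qC} and the claim give $\tau(C_i,P)\asymp T_i$. As $T_0=o(T_i)$, it follows from \eqref{eq:tau} that $H_i=H(C_i)\asymp T_i$.

Choose $\phi\approx e$ with $\fq(\phi)=o(T_0)$, and put $\phi_i=\phi(1-e_{i-1})$. We show by induction on $i\ge1$ that
\[
\fq(\phi_i)=O(T_0)\qquad\text{and}\qquad|\phi_i|^2=O(T_0/T_i).
\]
The first bound holds for $\phi_1=\phi-\phi e_0$. If the first bound holds for $\phi_i$ and the second fails, then $\fq(\phi_i/|\phi_i|)=o(T_i)$. The standard part of $\phi_i/|\phi_i|$ is then a non-zero element of $Re_{i-1}$ that is annihilated by $e_{i-1}$ on the right, which is impossible. The second bound gives $\fq(\phi_ie_i)=O(T_0)$, and hence the first bound for $\phi_{i+1}=\phi_i-\phi_ie_i$.

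Put $\psi_i'=\st\bigl(\phi_i\sqrt{H_i/T_0}\bigr)$. Since $\phi=\phi e_0+\sum_{i\ge1}\phi_ie_i$, we obtain
\[
\frac{eP^\perp}{\sqrt{T_0}}+\sum_{i=1}^q\frac{\psi_i'e_iP^\perp}{\sqrt{H_i}}\approx\frac{\phi P^\perp}{\sqrt{T_0}}\approx0.
\]
Let $p_i:C\to C_i$ be the quotient maps. Modulo $U$ we may replace $e_{C_i}P^\perp$ by $p_i^*[P_i]/\deg p_i$, and $e=ee_{C_0}$. Applying $p_{0*}$ gives the assertion for the pattern with projector $p_{0*}ep_0^*/\deg p_0$ and with $\psi_i=p_{0*}\psi_i'p_i^*/\deg p_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core} using Proposition \ref{prop:pattern}]
For a pattern $\fp$, take $\varepsilon$ from Proposition \ref{prop:pattern}. Let $\Sigma_\fp$ be the internal set of points $P$ with $\kappa_\fp(P)\le\varepsilon$ such that $F_\fp(P)$ has distance at most $\varepsilon/4$ from $U_0$. By \eqref{eq:tau} and saturation, the vectors $[P_0]/\sqrt{\tau(C_0,P)}$ and $[P_i]/\sqrt{H_i}$ are bounded by a real constant on the set $\{\kappa_\fp\le1\}$. So $F_\fp$ is bounded there as well. A ball of real radius in $U_0$ is covered by $c^{1+u}$ balls of radius $\varepsilon/4$, for some real $c$. Therefore $\#\Sigma_\fp\le c^{1+u}/\varepsilon$.

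The same boundedness shows that $|F_{\fp'}-F_\fp|\le\varepsilon/8$ on $\{\kappa_\fp\le1\}$ if $\fp'$ has the same tower as $\fp$ and its data $(e,\psi_1,\dots,\psi_q)$ are close enough to those of $\fp$. There are finitely many towers, and these data lie in finite-dimensional real vector spaces. So countably many such neighborhoods cover all patterns. By Lemma \ref{lem:pattern}, countably many sets $\Sigma_\fp$ cover $\Sigma$. By saturation, finitely many do.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pattern}]
Suppose that no real $\varepsilon$ works. By saturation, there is an infinite internal set $\Sigma'$ on which $\kappa_\fp\approx0$ and on which all values of $F_\fp$ are infinitely close to each other. This set is uncountable. We distinguish two cases according to the values of $\tau(C_0,\cdot)$ on it.

\textit{Case 1: There are countably many values.} Some value $T_0$ is then taken on an uncountable subset $\Sigma''$. Fix $P^*\in\Sigma''$ and a non-constant map $\pi_0:C_0\to\IP^1$ over $\IK(T_0)$. Shrinking $\Sigma''$, we may assume that the points $\pi_0(P_0)$ are pairwise distinct.

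We use Section \ref{sec:aux} with the factors indexed by $0,\dots,q$. Take $A=J_0$ and $Z_i=C_i$, and put $T_i=H_i$ for $i\ge1$. Let $\pi_i$ be the composite of $C_i\to C_0$ with $\pi_0$. Put $f_0(z)=z-P_0^*$. For $i\ge1$, let $f_i(z)$ be the tuple of the images of $z-P_i^*$ under a basis of $\Hom(J_i,J_0)$. Expressing the $\psi_i$ in these bases, we arrange that
\[
\Psi f(z_0,\dots,z_q)=\frac{e(z_0-P_0^*)}{\sqrt{T_0}}+\sum_{i=1}^q\frac{\psi_i(z_i-P_i^*)}{\sqrt{H_i}}.
\]
For $P\in\Sigma''$, the point $x=(P_0,\dots,P_q)$ is moderate by \eqref{eq:tau}, and $\Psi f(x)=F_\fp(P)-F_\fp(P^*)\approx0$. For $i\ge1$, we also have $h_{\ol N_i}(x)=h(\pi_0(P_0))/H_i\approx0$. Hence $h_{\ol D}(x)\approx0$ for $\ol D=\ol M+\sum_{i\ge1}\ol N_i$. Proposition \ref{prop:dyson} gives a contradiction once we show that $\Theta\ol D^{q+2}$ is not infinitesimal.

For $0\le i\le q$, put
\[
Z^{(i)}=C_0\times\{(P_1^*,\dots,P_i^*)\}\times C_{i+1}\times\dots\times C_q,\qquad a_i=\ol M^2\,\ol O_{i+1}\cdots\ol O_q\cdot Z^{(i)}.
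\]
Nefness gives $\Theta\ol D^{q+2}\ge T_0a_0$. Let $\ell$ be a non-zero linear form on $\IP^1$ that vanishes at $\pi_0(P_0^*)$. Then $\sum_v\log\sup\|\ell\|_v=O(T_0)$. The divisor of $\pi_i^*\ell$ on $Z^{(i-1)}$ contains $Z^{(i)}$, and its other components contribute non-negatively to intersection numbers. The induction formula for arithmetic intersection numbers therefore yields
\[
a_{i-1}\ge a_i-O(T_0)\cdot\bigl(M^2O_{i+1}\cdots O_q\cdot Z^{(i-1)}\bigr).
\]
By \eqref{eq:geom}, the last factor is $O(1/(T_0T_i))$. Since $T_0=o(T_i)$, we get $T_0a_0\ge T_0a_q-o(1)$.

On the curve $Z^{(q)}\cong C_0$, we have $h_{\ol M}(Q)\ge|e(Q-P_0^*)|^2/T_0$ by \eqref{eq:hM}. If the essential minimum of $\ol M$ on this curve were infinitesimal, an infinite internal set of points would have infinitesimal height. That would contradict Proposition \ref{prop:gap}. Moreover $T_0\deg(M|_{Z^{(q)}})$ is not infinitesimal, because $e\ne0$. By \eqref{eq:zhang}, $T_0a_q$ is not infinitesimal. This settles the first case.

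\textit{Case 2: There are uncountably many values.} A class of scales modulo $\asymp$ is countable, so infinitely many classes occur. Fix an integer
\[
t>g_0+\sum_{i=1}^q(3g_i-3).
\]
Choose points in $t+1$ different classes and discard the lowest one. We obtain $P^{(1)},\dots,P^{(t)}\in\Sigma'$ whose scales $\tau_a=\tau(C_0,P^{(a)})$ satisfy
\[
H(C_0)=o(\tau_1),\qquad\tau_a=o(\tau_{a+1}),\qquad\tau_t=o(H_1)\ \text{ if }q\ge1.
\]

We apply Section \ref{sec:aux} with $A=J_0$, which is defined over $\IK^\circ(\tau_1)$. The first $t$ factors are copies of $C_0$, with scales $\tau_a$ and with the map $z\mapsto(2g_0-2)z-K_{C_0}$ to $J_0$. The point $P_0^{(a)}$ is not defined over $\IK^\circ(\tau_a)$, by the definition of $\tau_a$. So it is a generic point of $C_0$ over that field.

The remaining factors come from the $C_i$ with $i\ge1$. Let $y_i$ be the point in a power of $J_0$ whose coordinates are
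\[
\chi\bigl((2g_i-2)P_i^{(a)}-K_{C_i}\bigr),
\]
where $1\le a\le t$ and $\chi$ runs through a basis of $\Hom(J_i,J_0)$. Let $Y_i$ be the Zariski closure of $y_i$ over $\IK^\circ(H_i)$. The curve $C_0$ and all the points $P_0^{(a)}$ are defined over $\IK^\circ(H_i)$. Adjoin the moduli point of $C_i$ to this field and take the algebraic closure. Over the resulting subfield of $\IK(H_i)$, the map $C_i\to C_0$, the points $P_i^{(a)}$, and hence $y_i$ are defined. It follows that
\begin{equation}\label{eq:dimY}
\dim Y_i\le3g_i-3,
\end{equation}
independently of $t$. If $Y_i$ is a point, then $|y_i|^2=o(H_i)$ by Lemma \ref{lem:ST}, and we omit it. Otherwise we take $Y_i$ as a factor, with scale $H_i$ and with its inclusion as the map to a power of $J_0$. On every factor, Noether normalization provides a finite map to projective space over the relevant field $\IK^\circ(\cdot)$.

The points $P_0^{(a)}$ and $y_i$ form a moderate point $x$ that has the genericity required in Proposition \ref{prop:vojta}. Using $e$ and the $\psi_i$, we choose the real homomorphisms so that
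\[
\Psi f(x)\approx\bigl(F_\fp(P^{(a)})-F_\fp(P^{(t)})\bigr)_{1\le a<t}\approx0.
\]
Proposition \ref{prop:vojta} gives a contradiction once we verify its hypothesis on null vectors.

Put $W=e\Lie(J_0)$, so that $\dim W\ge2$. Consider a general complex point $(z_1,\dots,z_t,y)$ of $C_0^t\times\prod Y_i$. Let $\ell_a\subset W^t$ be the image under $e$ of the tangent line at $z_a$, placed in the $a$-th coordinate. If $(v_1,\dots,v_t,w)$ is a null vector of $\mu$, then $(ev_a)_a$ lies in a subspace $E\subset\Lie(J_0)^t$ that depends only on $y$. This subspace is the sum of the diagonal and a linear image of the tangent space of $\prod Y_i$ at $y$. By \eqref{eq:dimY}, we have $\dim E<t$.

Suppose that, for every $a\le t$, there is a null vector with $v_a\ne0$ at a general point. Then $\ell_a\subset E+\sum_{b\ne a}\ell_b$. The right side does not depend on $z_a$. As $z_a$ varies, the lines $\ell_a$ span the $a$-th copy of $W$. Hence $W^t\subset E+\sum_b\ell_b$, and so $2t\le\dim E+t<2t$. This is impossible. The hypothesis of Proposition \ref{prop:vojta} therefore holds for some $a$, and the proof is complete.
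\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} F. Barroero and L. Capuano, \textit{Unlikely intersections in families of abelian varieties and the polynomial Pell equation}, Proc. Lond. Math. Soc. 120 (2020).

\bibitem{BD} F. Barroero and G. A. Dill, \textit{On the Zilber--Pink conjecture for complex abelian varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{BMZ} E. Bombieri, D. Masser, and U. Zannier, \textit{Intersecting a curve with algebraic subgroups of multiplicative groups}, Int. Math. Res. Not. (1999).

\bibitem{DM} L. DeMarco and N. M. Mavraki, \textit{Elliptic surfaces and intersections of adelic $\IR$-divisors}, J. Eur. Math. Soc. 26 (2024).

\bibitem{Di} G. A. Dill, \textit{Generalized Vojta--R\'emond inequality}, Int. J. Number Theory 16 (2020).

\bibitem{DGH} V. Dimitrov, Z. Gao, and P. Habegger, \textit{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

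\bibitem{DP} N. Dogra and S. Pandit, \textit{A Buium--Coleman bound for the Zilber--Pink conjecture for curves inside abelian varieties}, arXiv:2608.24474.

\bibitem{DS} L. van den Dries and K. Schmidt, \textit{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. 76 (1984).

\bibitem{EV} H. Esnault and E. Viehweg, \textit{Dyson's lemma for polynomials in several variables (and the theorem of Roth)}, Invent. Math. 78 (1984).

\bibitem{Ev} J.-H. Evertse, \textit{An explicit version of Faltings' product theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995).

\bibitem{Fa} G. Faltings, \textit{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991).

\bibitem{GGK} Z. Gao, T. Ge, and L. K\"uhne, \textit{The uniform Mordell--Lang conjecture}, arXiv:2105.15085.

\bibitem{Ge} T. Ge, \textit{Intersecting subvarieties of abelian schemes with group subschemes I}, arXiv:2411.16108.

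\bibitem{HP} P. Habegger and J. Pila, \textit{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{Ku} L. K\"uhne, \textit{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem{OAI} OpenAI, \textit{The abelian Zilber--Pink conjecture}, preprint dated 24 September 2026, github.com/openai/math.

\bibitem{Pi} R. Pink, \textit{A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang}, preprint, 2005.

\bibitem{Re} G. R\'emond, \textit{Intersection de sous-groupes et de sous-vari\'et\'es II}, J. Inst. Math. Jussieu 6 (2007).

\bibitem{St} M. Stoll, \textit{Uniform bounds for the number of rational points on hyperelliptic curves of small Mordell--Weil rank}, J. Eur. Math. Soc. 21 (2019).

\bibitem{Ul} E. Ullmo, \textit{Positivit\'e et discr\'etion des points alg\'ebriques des courbes}, Ann. of Math. 147 (1998).

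\bibitem{Vi} E. Viada, \textit{The intersection of a curve with a union of translated codimension-two subgroups in a power of an elliptic curve}, Algebra Number Theory 2 (2008).

\bibitem{Vo} P. Vojta, \textit{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991).

\bibitem{Yu} X. Yuan, \textit{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem{YZ} X. Yuan and S.-W. Zhang, \textit{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\bibitem{Zh95} S.-W. Zhang, \textit{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995).

\bibitem{Zh98} S.-W. Zhang, \textit{Equidistribution of small points on abelian varieties}, Ann. of Math. 147 (1998).

\bibitem{Zi} B. Zilber, \textit{Exponential sums equations and the Schanuel conjecture}, J. Lond. Math. Soc. 65 (2002).

\end{thebibliography}

\end{document}
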